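\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{axiom}{Axiom}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MA}{\mathrm{MA}_{\omega_1}}

\begin{document}
\title[The Lindel\"of property in Banach spaces $C(K\times K)$]{The Lindel\"of property in Banach spaces $C(K\times K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under Martin's axiom $\MA$, we give an internal characterization of the compact spaces $K$ for which $C_p(K)$ is Lindel\"of, and prove that they are closed under countable products. Under the Proper Forcing Axiom, the product of two weakly Lindel\"of Banach spaces is weakly Lindel\"of. In contrast, $\diamondsuit$ yields a weakly Lindel\"of space $C(K)$ such that neither $C_p(K)\times C_p(K)$ nor $C_p(K\times K)$ is Lindel\"of. Thus Corson's square problem for spaces $C(K)$, and Arhangel'skii's square problem for compact spaces, are undecidable in ZFC.
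\end{abstract}

\maketitle

\section{Introduction}

A classical problem in the theory of nonseparable Banach spaces is to understand the spaces that are Lindel\"of in their weak topology. Its companion in general topology concerns the spaces $C_p(K)$ of continuous functions with the topology of pointwise convergence. Three basic questions arise.
\begin{itemize}
\item[(A)] If a Banach space $E$ is weakly Lindel\"of, is $E\times E$ weakly Lindel\"of?
\item[(B)] If $K$ is compact and $C_p(K)$ is Lindel\"of, are $C_p(K)\times C_p(K)$ and $C_p(K\times K)$ Lindel\"of?
\item[(C)] Which property of $K$ corresponds to the Lindel\"of property of $C_p(K)$?
\end{itemize}
Question (A) goes back to Corson \cite{Corson}; see also \cite{CNO}. Questions (B) and (C) are the compact cases of problems of Arhangel'skii \cite{ArhProblems}, \cite{Arh}; the characterization problem is recalled as unsolved in the recent paper \cite{OsRez}. For zero-dimensional compacta, $C_p(K)\times C_p(K)$ is a continuous image of $C_p(K)$, so the square causes no difficulty; see \cite{Okunev}, \cite[Section 5]{KM}. Examples concerning products of function spaces over $\sigma$-compact spaces are given in \cite{OT}.

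Weakly Lindel\"of spaces also include the spaces with few operators that Koszmider and Zieli\'nski \cite{KZ} obtained from $\clubsuit$, building on \cite{DJP}. That technique was used in \cite{CK}, and by Candido in \cite{Candido}, to examine how much of the structure of $C(K)$ survives in $C(K\times K)$. For Corson's property (C), the convex weakening of the weak Lindel\"of property, Koszmider and Silber \cite{KS} showed under $\diamondsuit$ that it need not survive.

Our aim is to answer (A), (B) and (C) under forcing axioms, and to show that ZFC does not suffice for these answers. We say that a compact space $K$ has the \emph{limit separation property} if, given pairs $(A_\alpha,B_\alpha)$, $\alpha<\omega_1$, of disjoint closed subsets of $K$, there is an uncountable $J\subseteq\omega_1$ such that the sets
\begin{gather*}
\{x: x\in A_\alpha\text{ for uncountably many }\alpha\in J\},\\
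\{x: x\in B_\alpha\text{ for uncountably many }\alpha\in J\}
\end{gather*}
have disjoint closures. Our main result is the following.

\begin{theorem}\label{main1}
Assume $\MA$. For a compact space $K$, the following are equivalent:
\begin{itemize}
\item[(1)] $C_p(K)$ is Lindel\"of;
\item[(2)] $K$ has countable tightness and some Lindel\"of subspace of $C_p(K)$ separates the points of $K$;
\item[(3)] $K$ has the limit separation property;
\item[(4)] the countable power of $(C(K),w)$ is Lindel\"of;
\item[(5)] $C(K)$ is weakly Lindel\"of.
\end{itemize}
The compact spaces satisfying these conditions are closed under countable products.
\end{theorem}

Under the Proper Forcing Axiom (PFA), the tightness assumption in (2) is known to be redundant. This allows us to treat arbitrary Banach spaces.

\begin{theorem}\label{main2}
Assume PFA. A Banach space $E$ is weakly Lindel\"of if and only if $(B_{E^*},w^*)$ has the limit separation property. If $E_j$, $j<\omega$, are weakly Lindel\"of Banach spaces, then $\prod_{j<\omega}(E_j,w)$ is Lindel\"of, and the injective tensor product $E_0\hat{\otimes}_\varepsilon E_1$ is weakly Lindel\"of.
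\end{theorem}

In other models of set theory, the Lindel\"of property can be lost at any prescribed power.

\begin{theorem}\label{main3}
Assume that there is a free Suslin tree, as is the case under $\diamondsuit$. For every $2\leq d\leq\omega$, there is a compact space $K$ such that $C(K)^n$ is weakly Lindel\"of for every integer $1\leq n<d$, while neither $C_p(K)^d$ nor $C_p(K\times K)$ is Lindel\"of.
\end{theorem}

Consequently, (B), and (A) for spaces of the form $C(K)$, are undecidable in ZFC, provided that ZFC is consistent. For arbitrary Banach spaces, (A) is undecidable provided that ZFC together with PFA is consistent.

The closest earlier results under forcing axioms are Arhangel'skii's theorem on tightness, quoted as (F5) below, and the theorem of Okunev and Reznichenko \cite{OR} that, under PFA, separable compact subspaces of $C_p(Y)$ are metrizable whenever $Y$ is Lindel\"of. Related theorems on property (C) appear in \cite{FPR} and \cite{MP}. The idea of reaching the weak Lindel\"of property through uniform convergence on countable sets comes from Orihuela \cite{Orihuela} and from \cite{CNO}. Both of our main arguments have a model in the work of Marun \cite{Marun} on the fine wedge topology: infinitely branching Suslin trees are Lindel\"of in that topology, whereas under $\MA$ no Aronszajn tree is.

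Section \ref{Sec-Prelim} fixes the terminology and lists the published results that we use. In Section \ref{Sec-Suslin}, we combine a free Suslin tree with the Borsuk--Ulam theorem to prove Theorem \ref{main3}. Section \ref{Sec-Auxiliary} develops the consequences of the limit separation property that hold in ZFC. Section \ref{Sec-Martin} derives this property from the Lindel\"of property in several steps and ends with the proof of Theorem \ref{main1}. Section \ref{Sec-Geo} contains Theorem \ref{main2} and further consequences.

\section{Basic Terminology}
\label{Sec-Prelim}

Topological spaces are Tychonoff, compact spaces are nonempty, and Banach spaces are real. The weak and weak$^*$ topologies are denoted by $w$ and $w^*$, the closed dual unit ball of $E$ by $B_{E^*}$, and the open ball with center $x$ and radius $r$ by $B(x,r)$. We regard $(E,w)$ as a subspace of $C_p(B_{E^*},w^*)$. For $K$ compact, $f\in C(K)$, $D\subseteq K$ and a pair $p=(x,x')\in K^2$, we write
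\[\|f\|_D=\sup_{x\in D}|f(x)|,\qquad p(f)=f(x)-f(x').\]

The expression \emph{almost all} means all but countably many. A \emph{condensation point} of an indexed family $(y_\alpha)_{\alpha\in I}$ is a point each of whose neighborhoods contains $y_\alpha$ for uncountably many $\alpha\in I$. In a Lindel\"of space, every family with an uncountable index set has a condensation point. A space has \emph{countable tightness} if each point in the closure of a set lies in the closure of a countable subset of it.

We use the following known theorems.
\begin{itemize}
\item[(F1)] (Asanov; see \cite[Chapter I]{Arh}.) If $C_p(X)$ is Lindel\"of, then $X$ has countable tightness.
\item[(F2)] (See \cite[3.12.8]{Engelking}.) Finite products and continuous images of compact spaces of countable tightness have countable tightness.
\item[(F3)] (Baturov \cite{Baturov}; see \cite[Chapter III]{Arh}.) If $X$ is $\sigma$-compact, a subspace of $C_p(X)$ with no uncountable relatively closed discrete subset is Lindel\"of.
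\item[(F4)] (Shapirovskii \cite{Shap}.) Under $\MA$, every ccc compact space of countable tightness is separable.
\item[(F5)] (Arhangel'skii \cite[Chapter IV]{Arh}; see also the introduction of \cite{MP}.) Under PFA, if $Y$ is Lindel\"of, then every compact subspace of $C_p(Y)$ has countable tightness.
\end{itemize}

Recall that PFA implies $\MA$. We apply the latter in the following standard form.

\begin{axiom}[$\MA$]
Let $\mathbb P$ be a ccc partial order and let $p_\alpha\in\mathbb P$ for $\alpha<\omega_1$. Given at most $\omega_1$ dense subsets of $\mathbb P$, there is a filter that meets all of them and contains $p_\alpha$ for uncountably many $\alpha$.
\end{axiom}

To obtain the last clause from the usual formulation, use the ccc to find a condition all of whose extensions are compatible with $p_\alpha$ for uncountably many $\alpha$, and work below it.

\section{Free Suslin Trees and Jensen's Principle}
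\label{Sec-Suslin}

In this section we prove Theorem \ref{main3}. For $s,t\in\omega^{<\omega_1}$, we write $|s|$ for the length of $s$, $s\leq t$ if $t$ extends $s$, and $s\wedge t$ for the longest common initial segment. We fix a tree $T\subseteq\omega^{<\omega_1}$, closed under initial segments, with the following properties:
\begin{itemize}
\item[(T1)] each level $T_\alpha=\{t\in T:|t|=\alpha\}$, $\alpha<\omega_1$, is countable and nonempty;
\item[(T2)] $s^\frown m\in T$ for all $s\in T$ and $m<\omega$;
\item[(T3)] if $s_1,\ldots,s_k\in T$ are distinct and of the same length, then
\[T[\bar s]=\{(u_1,\ldots,u_k)\in T^k: u_i\geq s_i\text{ for all }i,\ |u_1|=\cdots=|u_k|\},\]
ordered coordinatewise, has no uncountable antichain.
\end{itemize}
A Suslin tree satisfying (T3) is called \emph{free}, or \emph{full}. Such trees exist under Jensen's principle $\diamondsuit$; see \cite[Section 6]{TodTrees}. Restricting a normal free Suslin tree to its root and its limit levels gives every node infinitely many immediate successors, and the result can be represented as above.

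Fix $2\leq d\leq\omega$ and put $Y=[-1,1]^d$. For $1\leq n<d$, let $\mathbb S^n\subseteq Y$ be the Euclidean unit sphere on the first $n+1$ coordinates. Choose $\nu:\omega_1\to\{n:1\leq n<d\}$ with all fibers stationary. For each $\alpha<\omega_1$, choose a sequence $(y_{\alpha,m})_{m<\omega}$ in $\mathbb S^{\nu(\alpha)}$ that clusters at every point of this sphere.

To each $s\in T$ we attach two blocks, $Y_s=\{s\}\times Y$ and $B_s=\{s\}\times[0,\omega]$, all blocks being regarded as disjoint. Let $L$ be their union and let $K=L\cup\{\infty\}$. For $t\in T$ and $\alpha<\omega_1$, put
\[L_t=\bigcup_{s\leq t}Y_s\cup\bigcup_{s<t}B_s,\qquad
L^\alpha=\bigcup_{|s|\leq\alpha}Y_s\cup\bigcup_{|s|<\alpha}B_s.\]
If $t$ and $u$ are incomparable and $s=t\wedge u$, then $L_t\cap L_u=L_s\cup B_s$. Define $F_t:L_t\to Y$ by $F_t(s,y)=y$ on $Y_s$ for $s\leq t$, and on $B_s$, where $s^\frown m\leq t$, by
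\begin{equation}\label{Eq:Jump}
F_t(s,j)=\begin{cases}-y_{|s|,m}&\text{if }j<m,\\ \phantom{-}y_{|s|,m}&\text{if }m\leq j\leq\omega.\end{cases}
\end{equation}
Note that $F_u$ extends $F_t$ when $t\leq u$.

As $m\to\infty$, the functions \eqref{Eq:Jump} develop a discontinuous jump between antipodal points. This will destroy the Lindel\"of property of the $d$-th power. A function with values in $\R^n$, however, takes equal values at some antipodal pair of $\mathbb S^n$, and this will preserve the property in the lower powers.

\begin{definition}
For $\phi\in C(Y)$ and $t\in T$, let $\phi^t:K\to\R$ be equal to $\phi\circ F_t$ on $L_t$ and to $0$ elsewhere. For $\psi\in C([0,\omega])$, let $\psi_t:K\to\R$ be given by $\psi_t(t,j)=\psi(j)$ on $B_t$ and by $0$ elsewhere. We call $\phi^t$ and $\psi_t$ \emph{basic functions} of level $|t|$, and give $K$ the coarsest topology making all of them continuous. The same notation is used when $\phi$ and $\psi$ take values in $\R^n$.
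\end{definition}

The sets $L_t$ and $B_t$ are clopen, and the points $(t,j)\in B_t$ with $j<\omega$ are isolated. The natural maps $Y\to Y_t$ and $[0,\omega]\to B_t$ are homeomorphisms.

\begin{lemma}\label{Lem:Compact}
The space $K$ is compact Hausdorff, and the basic functions span a dense subspace of $C_0(L)$. Every Radon measure on $L$ is concentrated on some $L^\alpha$.
\end{lemma}
\begin{proof}
The basic functions separate the points of each block. The characteristic functions of the sets $L_t$ and $B_t$ separate different blocks from each other and from $\infty$. Hence $K$ is Hausdorff.

Let $\mathcal V$ be an ultrafilter on $K$. Every basic function vanishes outside some $L_t$, so $\mathcal V$ converges to $\infty$ if it contains no $L_t$. If it contains some $B_s$, it converges in $B_s$. In the remaining case, choose a minimal $t$ with $L_t\in\mathcal V$, and let $y=\lim_{\mathcal V}F_t$. For $u\geq t$, we have $\lim_{\mathcal V}\phi^u=\phi(y)=\phi^u(t,y)$. For $u\not\geq t$, the node $s=t\wedge u$ lies strictly below $t$, and $L_t\cap L_u\subseteq L_s\cup B_s\notin\mathcal V$. Thus $\lim_{\mathcal V}\phi^u=0=\phi^u(t,y)$. Also $\lim_{\mathcal V}\psi_u=0=\psi_u(t,y)$ for every $u$. Therefore $\mathcal V$ converges to $(t,y)$, and $K$ is compact.

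If $s=t\wedge u$, then $\phi^t\chi^u=(\phi\chi)^s+\psi_s$ for a suitable $\psi$. The product of $\psi_s$ with any basic function is again basic. Thus the span of the basic functions is an algebra, and the Stone--Weierstrass theorem applies. The last assertion follows from regularity, since each compact subset of $L$ is covered by finitely many sets $L_t$.
\end{proof}

\begin{proposition}\label{Prop:NotLindelof}
Neither $C_p(K)^d$ nor $C_p(K\times K)$ is Lindel\"of.
\end{proposition}
\begin{proof}
Let $e=(2,0,0,\ldots)\in\R^d$. Let $G_t:K\to\R^d$ be equal to $e+F_t$ on $L_t$ and to $0$ elsewhere. Its coordinates $G_{t,j}$, $j<d$, are basic functions of norm at most $3$. Suppose that $G\in C_p(K)^d$ is a condensation point of $(G_t)_{t\in T}$. Then $G$ is the pointwise limit of this family along a free ultrafilter $\mathcal V$ on $T$. The set
\[b=\{s\in T:\{t:t\geq s\}\in\mathcal V\}\]
is a nonempty chain, closed under initial segments.

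Assume first that $b$ has a largest element $s$. Then $\{t:t>s\}\in\mathcal V$, and the integer $m(t)$ defined by $s^\frown m(t)\leq t$ tends to infinity along $\mathcal V$. Put $y=\lim_{\mathcal V}y_{|s|,m(t)}\in\mathbb S^{\nu(|s|)}$. By \eqref{Eq:Jump}, $G(s,j)=e-y$ for all $j<\omega$, while $G(s,\omega)=e+y$. This contradicts the continuity of $G$.

Assume next that $b$ has no largest element. Then the set $W=\bigcup_{s\in b}L_s$ equals $\bigcup_{s\in b}(Y_s\cup B_s)$. The first coordinate of $G$ is at least $1$ on $W$. It vanishes outside $W$, because $L_t$ meets $Y_s\cup B_s$ only if $t\geq s$. So $W$ is compact. This is impossible, since $W$ is the union of a strictly increasing chain of open sets with no last member.

Thus $(G_t)$ has no condensation point. Now fix distinct isolated points $z_j\in L$, $j<d$, and put
\[\widetilde G_t(x,x')=\sum_{j<d}2^{-j}G_{t,j}(x)1_{\{z_j\}}(x').\]
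These functions belong to $C(K\times K)$. The continuous map $f\mapsto(2^jf(\cdot,z_j))_{j<d}$ from $C_p(K\times K)$ to $C_p(K)^d$ sends $\widetilde G_t$ to $G_t$. Hence $(\widetilde G_t)$ has no condensation point either.
\end{proof}

For the rest of this section, fix $1\leq n<d$ and let $E=C_0(L,\R^n)$. Denote by $E_\alpha$ the linear span of the $\R^n$-valued basic functions of level less than $\alpha$. It is norm separable for $\alpha<\omega_1$. Call a pair $(\phi,c)\in C(Y,\R^n)\times\R^n$ \emph{balanced} if
\[\phi(y)=\phi(-y)=c\quad\text{for some }y\in\mathbb S^n.\]
By the Borsuk--Ulam theorem, every $\phi$ occurs in a balanced pair. We write
\[[\phi,c]^t=\phi^t+c\,1_{B_t}\in E.\]

\begin{lemma}\label{Lem:Converge}
Let $(\phi,c)$ be balanced and let $t\in T$ satisfy $\nu(|t|)=n$. There are integers $m_l\to\infty$ such that $[\phi,c]^{u_l}\to[\phi,c]^t$ weakly, for every choice of nodes $u_l\geq t^\frown m_l$.
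\end{lemma}
\begin{proof}
Take $y\in\mathbb S^n$ with $\phi(\pm y)=c$, and choose $m_l\to\infty$ with $y_{|t|,m_l}\to y$. On $L_t$, the functions $[\phi,c]^{u_l}$ agree with $\phi^t$. On $B_t$, they take the values $\phi(\pm y_{|t|,m_l})$, which tend to $c$. Outside $L_t\cup B_t$, the function $[\phi,c]^{u_l}$ can be nonzero only on blocks indexed by extensions of $t^\frown m_l$, so at each such point it vanishes for large $l$. The sequence is therefore bounded and pointwise convergent to $[\phi,c]^t$. Weak convergence follows from the dominated convergence theorem.
\end{proof}

\begin{lemma}\label{Lem:Approx}
Let $0<\delta<\omega_1$ be a limit ordinal and let $f\in E$. There is $g\in E$ that agrees with $f$ on $L^\delta$ and is a norm limit of functions of the form
\begin{equation}\label{Eq:Approx}
h+\sum_{i=1}^k[\phi_i,c_i]^{t_i},
\end{equation}
where $h\in E_\delta$, $k\geq1$, the nodes $t_i\in T_\delta$ are distinct, and the pairs $(\phi_i,c_i)$ are balanced.
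\end{lemma}
\begin{proof}
For $t\in T_\delta$, define $\phi_t(y)=f(t,y)$ for $y\in Y$, and choose $c_t$ so that $(\phi_t,c_t)$ is balanced. Let $g$ be equal to $f$ on $L^\delta$, to $c_t$ on $B_t$ for each $t\in T_\delta$, and to $0$ elsewhere.

Given $\epsilon>0$, take a finite sum $f'$ of basic functions with $\|f-f'\|<\epsilon$. Multiplication by $1_{L^\delta}$ fixes the basic functions of level less than $\delta$. For $|u|\geq\delta$, it sends $\phi^u$ to $\phi^{u|\delta}$ and $\psi_u$ to $0$. Hence
\[f'1_{L^\delta}=h'+\sum_{i=1}^k\chi_i^{t_i}\]
with $h'\in E_\delta$, $k\geq1$ and distinct $t_i\in T_\delta$. Evaluating on the blocks $Y_t$, $t\in T_\delta$, gives $\|\phi_{t_i}-\chi_i\|<\epsilon$ for all $i$, and $|c_t|<\epsilon$ for all other $t\in T_\delta$.

Choose $\alpha<\delta$ such that the nodes $s_i=t_i|\alpha$ are distinct, and put
\[v=h'-\sum_{i=1}^k(\phi_{t_i}-\chi_i)^{s_i}+\sum_{i=1}^k[\phi_{t_i},c_{t_i}]^{t_i}.\]
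This function has the form \eqref{Eq:Approx}. On $L^\delta$, the difference $v-f'$ is the sum of the functions $(\phi_{t_i}-\chi_i)^{t_i}-(\phi_{t_i}-\chi_i)^{s_i}$. They have norm less than $\epsilon$ and are supported on the pairwise disjoint sets $L_{t_i}\setminus L_{s_i}$. So $|v-g|<2\epsilon$ on $L^\delta$. Outside $L^\delta$, the only possible nonzero values of $g-v$ are the vectors $c_t$ with $t\notin\{t_1,\ldots,t_k\}$. Thus $|v-g|<2\epsilon$ everywhere. Since $\epsilon$ is arbitrary, this also proves that $g\in E$.
\end{proof}

\begin{proposition}\label{Prop:Lindelof}
The space $E$ is weakly Lindel\"of.
\end{proposition}
\begin{proof}
Let $\mathcal U$ be a cover of $E$ by finite intersections of open half-spaces. By Lemma \ref{Lem:Compact}, for each $U\in\mathcal U$ there is $\alpha<\omega_1$ such that membership in $U$ depends only on the restriction of a function to $L^\alpha$.

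For a sufficiently large regular $\theta$, take a countable elementary submodel $M$ of $H(\theta)$ containing $\mathcal U$ and all the parameters of the construction. Since $\nu^{-1}(n)$ is stationary, we can arrange that $\delta=M\cap\omega_1$ satisfies $\nu(\delta)=n$. We prove that $\mathcal U\cap M$ covers $E$.

Fix $f\in E$, and let $g$ be given by Lemma \ref{Lem:Approx}. Choose $U_0\in\mathcal U$ containing $g$. There are finitely many functionals $\mu_j\in B_{E^*}$ and a rational $r>0$ such that $U_0$ contains $\{x:\max_j|\mu_j(x-g)|<2r\}$. Put $V=\{x:\max_j|\mu_j(x-g)|<r\}$, so that
\begin{equation}\label{Eq:Ball}
B(x,r)\subseteq U_0\quad\text{for every }x\in V.
\end{equation}

Choose a function of the form \eqref{Eq:Approx} at distance less than $r$ from $g$. The spaces $E_\alpha$, $\alpha<\delta$, and the set of balanced pairs are separable and belong to $M$, so their intersections with $M$ are dense in them. We may therefore assume that $h$ and all the pairs $(\phi_i,c_i)$ belong to $M$. Choose $\alpha<\delta$ such that the nodes $s_i=t_i|\alpha$ are distinct. By (T1), they belong to $M$. Consequently, the map
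\[\Psi:T[\bar s]\to E,\qquad \Psi(\bar u)=h+\sum_{i=1}^k[\phi_i,c_i]^{u_i},\]
belongs to $M$, and $\|\Psi(\bar t)-g\|<r$. In particular, $\Psi(\bar t)\in V$. Let $\mathcal D\in M$ be the set of all $\bar v\in T[\bar s]$ for which there exists $U\in\mathcal U$ such that
\begin{equation}\label{Eq:Witness}
B(\Psi(\bar u),r)\subseteq U\quad\text{for all }\bar u\in T[\bar s]\text{ with }\bar u\geq\bar v.
\end{equation}

We claim that $\bar t$ has an extension in $\mathcal D$. Applying Lemma \ref{Lem:Converge} in each coordinate, we obtain immediate successors $\bar v_l$ of $\bar t$ in $T[\bar s]$ such that $\Psi(\bar u_l)\to\Psi(\bar t)$ weakly for every choice of $\bar u_l\geq\bar v_l$. Hence, for some $l$, all $\bar u\geq\bar v_l$ satisfy $\Psi(\bar u)\in V$. By \eqref{Eq:Ball}, this $\bar v_l$ belongs to $\mathcal D$.

The minimal elements of $\mathcal D$ form an antichain belonging to $M$. By (T3), it is countable and thus contained in $M$. Let $\bar v$ be the minimal element of $\mathcal D$ below $\bar v_l$. Since $\bar v\in M$, its coordinates have length less than $\delta$, and so $\bar v\leq\bar t$. By elementarity, \eqref{Eq:Witness} holds for $\bar v$ with some $U\in\mathcal U\cap M$. Then $g\in B(\Psi(\bar t),r)\subseteq U$. Since $U\in M$, membership in $U$ depends only on the restriction to $L^\delta$, where $f$ and $g$ agree. Therefore $f\in U$.
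\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
For $1\leq n<d$, the space $C(K)^n$ is isomorphic to $C_0(L,\R^n)\oplus\R^n$. It is weakly Lindel\"of by Proposition \ref{Prop:Lindelof}, because $\R^n$ is $\sigma$-compact. The remaining assertions are Proposition \ref{Prop:NotLindelof}.
\end{proof}

\section{Auxiliary results on steady sets of functions}
\label{Sec-Auxiliary}

No additional axioms are used in this section, and from now on $K$ is an arbitrary compact space. We first express the limit separation property in terms of functions.

\begin{definition}\label{Def:Steady}
A set $H\subseteq C(K)$ is \emph{steady} if, for every family $(f_\alpha)_{\alpha<\omega_1}$ in $H$ and every $\epsilon>0$, there are $g\in C(K)$ and an uncountable $J\subseteq\omega_1$ such that, for each $x\in K$,
\[|f_\alpha(x)-g(x)|\leq\epsilon\quad\text{for almost all }\alpha\in J.\]
\end{definition}

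The conclusion persists when $J$ is replaced by an uncountable subset. Thus the definition can be applied repeatedly to shrink an index set, and the same is true of the limit separation property.

\begin{proposition}\label{Prop:Internal}
The space $K$ has the limit separation property if and only if $C(K)$ is steady.
\end{proposition}
\begin{proof}
Suppose that $C(K)$ is steady, and let pairs $(A_\alpha,B_\alpha)$ be given. Choose $f_\alpha\in C(K)$ equal to $0$ on $A_\alpha$ and to $1$ on $B_\alpha$, and take $g$ and $J$ for $\epsilon=1/3$. The two sets in the definition of the limit separation property are contained in $\{g\leq1/3\}$ and $\{g\geq2/3\}$, respectively.

Conversely, let $(f_\alpha)$ and $\epsilon$ be given. After passing to an uncountable subfamily and adding a constant, we may assume that $0\leq f_\alpha\leq k\epsilon$ for a fixed integer $k\geq1$. For $0\leq j<k$, put
\[A^j_\alpha=\{f_\alpha\leq j\epsilon\},\qquad B^j_\alpha=\{f_\alpha\geq(j+1)\epsilon\}.\]
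Apply the limit separation property $k$ times, and then Urysohn's lemma. This gives an uncountable $J$ and continuous functions $u_j:K\to[0,1]$ such that $u_j(x)=0$ if $x\in A^j_\alpha$ for uncountably many $\alpha\in J$, and $u_j(x)=1$ if $x\in B^j_\alpha$ for uncountably many $\alpha\in J$. Let $g=\epsilon\sum_{j<k}u_j$.

Fix $x\in K$. For almost all $\alpha\in J$ and all $j<k$, the relation $x\in A^j_\alpha$ implies $u_j(x)=0$, and $x\in B^j_\alpha$ implies $u_j(x)=1$. For such an $\alpha$, choose $l<k$ with $l\epsilon\leq f_\alpha(x)\leq(l+1)\epsilon$. Then $u_j(x)=1$ for $j<l$ and $u_j(x)=0$ for $j>l$. So $l\epsilon\leq g(x)\leq(l+1)\epsilon$, as required.
\end{proof}

\begin{proposition}\label{Prop:Algebra}
If a steady subset of $C(K)$ separates the points of $K$, then $K$ has the limit separation property. This property is preserved by countable products.
\end{proposition}
\begin{proof}
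The set of constant functions is steady. Countable unions and norm closures of steady sets are steady as well. Let $H$ and $H'$ be steady, and let $f_\alpha\in H$, $f'_\alpha\in H'$ for $\alpha<\omega_1$. On an uncountable set of indices, all these functions have norm at most some $N$. Given $\epsilon>0$, two applications of Definition \ref{Def:Steady} yield $g,g'$ and a common uncountable set $J$ of such indices. For each $x$ and almost all $\alpha\in J$, we have
\[|(f_\alpha+f'_\alpha)(x)-(g+g')(x)|\leq2\epsilon,\qquad
|(f_\alpha f'_\alpha)(x)-(gg')(x)|\leq(2N+\epsilon)\epsilon.\]
Thus $H+H'$ and $H\cdot H'$ are steady. It follows that the closed unital algebra generated by a steady set is steady. The first assertion is now a consequence of the Stone--Weierstrass theorem and Proposition \ref{Prop:Internal}.

If $K=\prod_{j<\omega}K_j$ and each $C(K_j)$ is steady, then the continuous functions on $K$ that depend on a single coordinate form a steady set separating the points of $K$.
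\end{proof}

\begin{theorem}\label{Thm:Powers}
If $K$ has the limit separation property, then $C_p(K)^\omega$ is Lindel\"of. If, in addition, every Radon measure on $K$ has separable support, then $(C(K),w)^\omega$ is Lindel\"of.
\end{theorem}
\begin{proof}
These spaces embed in $C_p(K\times\omega)$ and $C_p(B_{C(K)^*}\times\omega)$, respectively. By (F3), it suffices to find a condensation point for an arbitrary family of sequences $(f_{\alpha,j})_{j<\omega}$, $\alpha<\omega_1$.

Since $C(K)$ is steady, we can choose uncountable sets $J_0\supseteq J_1\supseteq\cdots$ and functions $g_{k,j}\in C(K)$, $j\leq k$, such that for each $x\in K$ and $j\leq k$,
\[|f_{\alpha,j}(x)-g_{k,j}(x)|\leq2^{-k}\quad\text{for almost all }\alpha\in J_k.\]
For $j\leq k\leq l$ and $x\in K$, some $\alpha\in J_l$ satisfies this inequality for both $k$ and $l$. Hence $\|g_{k,j}-g_{l,j}\|\leq2^{-k}+2^{-l}$. So $(g_{k,j})_k$ converges in norm to some $g_j\in C(K)$, with $\|g_j-g_{k,j}\|\leq2^{-k}$. For every countable $D\subseteq K$ and every $k$, we obtain
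\[\max_{j\leq k}\|f_{\alpha,j}-g_j\|_{\overline D}\leq2^{1-k}\quad\text{for almost all }\alpha\in J_k.\]
Thus $(g_j)_{j<\omega}$ is a condensation point in $C_p(K)^\omega$. Under the additional hypothesis, any finitely many measures are supported on a single set $\overline D$, so it is also a condensation point in $(C(K),w)^\omega$.
\end{proof}

\begin{remark}
If $K\subseteq\R^\varGamma$ consists of countably supported points, its coordinate functions form a steady set. Hence Corson compacta have the limit separation property. The space $[0,\omega_1]$ does not, as shown by the pairs $([0,\alpha],[\alpha+1,\omega_1])$.
\end{remark}

\section{Lindel\"of subspaces of $C_p(K)$}
\label{Sec-Martin}

The core of Theorem \ref{main1} is the following result, whose proof occupies most of this section.

\begin{theorem}[$\MA$]\label{Thm:Steady}
If $K$ is a compact space of countable tightness, then every Lindel\"of subspace of $C_p(K)$ is steady.
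\end{theorem}

From a family witnessing that a set is not steady, we shall extract an uncountable subfamily with no condensation point. Countable tightness supplies the chain conditions through the next lemma.

\begin{lemma}\label{Lem:Tight}
Let $K$ be a compact space of countable tightness. For $\xi<\omega_1$, let $a_\xi\subseteq C(K)$ and $b_\xi\subseteq K^2$ be finite. Suppose that $p(f)=0$ whenever $f\in a_\xi$, $p\in b_\eta$ and $\xi<\eta$. Then, for every $r>0$, there are $\xi<\eta$ such that $|p(f)|<r$ for all $p\in b_\xi$ and $f\in a_\eta$.
\end{lemma}
\begin{proof}
We may assume that all $b_\xi$ have the same size $k$, and that $k\geq1$. Enumerate them as points of $(K^2)^k$, and let $q=(q_1,\ldots,q_k)$ be a condensation point of this family. By hypothesis and continuity, $q_i(f)=0$ for all $i$ and all $f\in\bigcup_\xi a_\xi$. By (F2), there is $\eta<\omega_1$ such that $q$ lies in the closure of $\{b_\xi:\xi<\eta\}$. The inequalities $|p_i(f)|<r$, for $i\leq k$ and $f\in a_\eta$, define a neighborhood of $q$. It contains some $b_\xi$ with $\xi<\eta$.
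\end{proof}

Let $I\subseteq\omega_1$ be uncountable and let $(O_s)_{s\in S}$ be subsets of $I$. We denote by $\mathbb P(O_s:s\in S)$ the set of pairs $(a,G)$, where $a\subseteq I$ and $G\subseteq S$ are finite and $a\cap O_s=\emptyset$ for all $s\in G$. A condition is extended by enlarging its two coordinates.

\begin{lemma}[$\MA$]\label{Lem:Avoid}
Suppose that $\mathbb P(O_s:s\in S)$ is ccc. Let at most $\omega_1$ sets $S_i\subseteq S$ be given such that, for each $i$, every finite subset of $I$ is disjoint from $O_s$ for some $s\in S_i$. Then there is an uncountable $J\subseteq I$ such that, for each $i$, the set $J$ is disjoint from $O_s$ for some $s\in S_i$.
\end{lemma}
\begin{proof}
The sets $\{(a,G):G\cap S_i\neq\emptyset\}$ are dense. Take a filter meeting all of them and containing $(\{\alpha\},\emptyset)$ for uncountably many $\alpha\in I$. Let $J$ be the union of the first coordinates of its members.
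\end{proof}

In the next three lemmas we work under the following assumptions:
\begin{itemize}
\item[$(*)$] $\MA$ holds; $K\subseteq\R^{\omega_1}$ is compact and has countable tightness; $f_\alpha\in C(K)$ is the $\alpha$-th coordinate function; and $H\subseteq C_p(K)$ is a Lindel\"of subspace containing every $f_\alpha$.
\end{itemize}
Let $\pi_\alpha:K\to\R^\alpha$ be the restriction map, and put
\[\mathcal A_\alpha=\{h\circ\pi_\alpha:h\in C(\pi_\alpha[K])\}\qquad(\alpha<\omega_1).\]
These are separable closed subalgebras of $C(K)$, and $\mathcal A_0$ consists of the constants. By the Stone--Weierstrass theorem, their union is $C(K)$, and $\bigcup_{\alpha<\delta}\mathcal A_\alpha$ is norm dense in $\mathcal A_\delta$ for every limit $\delta>0$. In particular, $C(K)$ has density at most $\omega_1$.

The first step is essentially the theorem of Okunev and Reznichenko \cite{OR}. We include a proof of the version that we need. Its first partial order is of a kind familiar from the construction of biorthogonal systems; compare \cite{TodBio}.

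\begin{lemma}\label{Lem:Monolithic}
Under $(*)$, the closure of every countable set $D\subseteq K$ is metrizable.
\end{lemma}
\begin{proof}
Otherwise, no $\pi_\alpha$ is injective on $\overline D$. By considering the first coordinate at which two points differ, we find an uncountable $I_0\subseteq\omega_1$, a number $\epsilon>0$ and pairs $p_\alpha\in\overline D\times\overline D$, $\alpha\in I_0$, such that
\[|p_\alpha(f_\alpha)|>3\epsilon,\qquad p_\alpha(f_\beta)=0\quad\text{for }\beta<\alpha.\]
Consider the finite sets $a\subseteq I_0$ such that $|p_\alpha(f_\beta)|<\epsilon$ for all distinct $\alpha,\beta\in a$, ordered by reverse inclusion. This partial order is ccc. Indeed, an uncountable set of conditions contains a $\varDelta$-system $\{R\cup c_\xi:\xi<\omega_1\}$ with root $R$ and $\max c_\xi<\min c_\eta$ for $\xi<\eta$. Lemma \ref{Lem:Tight}, applied to $\{f_\alpha:\alpha\in c_\xi\}$ and $\{p_\alpha:\alpha\in c_\xi\}$, provides two members whose union is a condition. By $\MA$, there is an uncountable $I\subseteq I_0$ with $|p_\alpha(f_\beta)|<\epsilon$ for all distinct $\alpha,\beta\in I$.

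Let $Z$ be the set of condensation points of $(f_\alpha)_{\alpha\in I}$ in $H$. If $g\in Z$ and $\alpha\in I$, then $|p_\alpha(g)|\leq\epsilon$. Hence $|p_\alpha(f_\alpha-g)|>2\epsilon$, and so $\|f_\alpha-g\|_D>\epsilon$. Choose a norm dense set $Z_0\subseteq Z$ of size at most $\omega_1$. For $q\in Z_0$, the compact set
\[Q_q=\prod_{x\in D}[q(x)-\epsilon,q(x)+\epsilon]\subseteq\R^D\]
contains no $f_\alpha|_D$ with $\alpha\in I$.

Let $S$ be a countable base of $\R^D$ closed under finite unions. Put $O_s=\{\alpha\in I:f_\alpha|_D\in s\}$ for $s\in S$, and $S_q=\{s\in S:Q_q\subseteq s\}$ for $q\in Z_0$. Conditions of $\mathbb P(O_s:s\in S)$ with the same second coordinate are compatible, so this partial order is ccc. By the compactness of $Q_q$, every finite subset of $I$ misses some $O_s$ with $s\in S_q$. Let $J\subseteq I$ be given by Lemma \ref{Lem:Avoid}.

Since $H$ is Lindel\"of, $(f_\alpha)_{\alpha\in J}$ has a condensation point $g\in Z$. Then $g|_D\in Q_q$ for some $q\in Z_0$. But $Q_q$ has an open neighborhood containing no $f_\alpha|_D$ with $\alpha\in J$, a contradiction.
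\end{proof}

In the second step, we find countably many open sets at each level $\beta$, in such a way that every function belongs to one of them at a level where it is already well approximated. For $p\in K^2$ and $r>0$, put
\[W(p,r)=\{f\in C(K):|p(f)|>r\}.\]

\begin{lemma}\label{Lem:Cover}
Under $(*)$, the space $K$ is the union of an increasing family $(K_\alpha)_{\alpha<\omega_1}$ of closed separable subspaces. Moreover, there are countable families $\mathcal W_\beta$, $\beta<\omega_1$, of open subsets of $C_p(K)$ such that:
\begin{itemize}
\item[(a)] if $\beta>0$, every member of $\mathcal W_\beta$ has the form $W(p,r)$, where $p(f_\alpha)=0$ for all $\alpha<\beta$;
\item[(b)] for all $g\in C(K)$ and $\epsilon>0$, there are $\beta<\omega_1$ and $W\in\mathcal W_\beta$ with $g\in W$ and $\operatorname{dist}(g,\mathcal A_{\beta+1})<\epsilon$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose an increasing family of nonempty countable sets $D_\alpha\subseteq K$, taking unions at limit stages, such that $\pi_\alpha[D_\alpha]$ is dense in $\pi_\alpha[K]$. Density is preserved at limit stages because basic open sets depend on finitely many coordinates. For the same reason, $\bigcup_\alpha D_\alpha$ is dense in $K$. Put $K_\alpha=\overline{D_\alpha}$. Then $\pi_\alpha[K_\alpha]=\pi_\alpha[K]$, and countable tightness gives $K=\bigcup_\alpha K_\alpha$.

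By Lemma \ref{Lem:Monolithic}, each $K_\alpha$ is metrizable. We can therefore choose a countable dense subset $\varPhi_\beta$ of
\[\{(x,x')\in K_{\beta+1}\times K_{\beta+1}:\pi_\beta(x)=\pi_\beta(x')\}.\]
Let $\mathcal W_\beta$ consist of the sets $W(p,r)$ with $p\in\varPhi_\beta$ and $r>0$ rational, and add the whole space $C(K)$ to $\mathcal W_0$. Then (a) holds.

We claim that, if $g\in C(K)$ satisfies $p(g)=0$ for all $p\in\bigcup_{\beta\geq\alpha}\varPhi_\beta$, then $g\in\mathcal A_\alpha$. By continuity, for each $\beta\geq\alpha$, the restriction of $g$ to $K_{\beta+1}$ is constant on the fibers of $\pi_\beta$. Since $\pi_\alpha:K_{\alpha+1}\to\pi_\alpha[K]$ is a quotient map, some $h\in\mathcal A_\alpha$ agrees with $g$ on $K_{\alpha+1}$. We check by induction that $g=h$ on $K_\beta$ for all $\beta>\alpha$. Limit stages follow from continuity. Suppose that $g=h$ on $K_\beta$, and let $x\in K_{\beta+1}$. Choose $x'\in K_\beta$ with $\pi_\beta(x')=\pi_\beta(x)$. Then
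\[g(x)=g(x')=h(x')=h(x).\]
Thus $g=h$ on $K$, which proves the claim.

For constant $g$, assertion (b) holds with $\beta=0$. Otherwise, let $\delta>0$ be least such that $g\in\mathcal A_\delta$. Whether $\delta$ is a successor or a limit, there is $\alpha<\delta$ with $\operatorname{dist}(g,\mathcal A_{\alpha+1})<\epsilon$. Since $g\notin\mathcal A_\alpha$, the claim gives $\beta\geq\alpha$ and $p\in\varPhi_\beta$ with $p(g)\neq0$. Take $W=W(p,r)$ with a rational $0<r<|p(g)|$.
\end{proof}

The third step produces a condensation point for uniform convergence on countable sets.

\begin{lemma}\label{Lem:Uniform}
Under $(*)$, there is $g\in H$ such that, for every countable $D\subseteq K$ and every $\epsilon>0$, we have $\|f_\alpha-g\|_D\leq\epsilon$ for uncountably many $\alpha$.
\end{lemma}
\begin{proof}
For each $\beta<\omega_1$, fix a countable norm dense set $R_\beta\subseteq\mathcal A_{\beta+1}$. Consider quadruples $i=(\beta,W,q,\epsilon)$, where $W\in\mathcal W_\beta$, $q\in R_\beta$ and $\epsilon>0$ is rational. Call $i$ \emph{relevant} if there are countable sets $X_i\subseteq K$ and $N_i\subseteq\omega_1$ such that
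\begin{equation}\label{Eq:Relevant}
\|f_\alpha-q\|_{X_i}>\epsilon\quad\text{for all }\alpha\notin N_i.
\end{equation}
Fix such sets for each relevant $i$. Let $S_i$ consist of the pairs $(i,F)$ with $F\subseteq X_i$ finite, and let $S$ be the union of the sets $S_i$. For $s=(i,F)\in S$, put
\begin{align*}
V_s&=\{f\in W:|f(x)-q(x)|<\epsilon\text{ for all }x\in F\},\\
O_s&=\{\alpha\in\omega_1\setminus N_i:f_\alpha\in V_s\}.
\end{align*}
The set $V_s$ is open in $C_p(K)$. We write $W_s=W$ and call $\beta$ the \emph{level} of $s$. Each level contains only countably many elements of $S$. By \eqref{Eq:Relevant}, for each relevant $i$, every finite subset of $\omega_1$ misses some $O_s$ with $s\in S_i$.

We show that $\mathbb P(O_s:s\in S)$ is ccc. Let $(a_\xi,G_\xi)$, $\xi<\omega_1$, be conditions. We may assume that the sets $G_\xi$ form a $\varDelta$-system with root $G$. The sets $G'_\xi=G_\xi\setminus G$ are pairwise disjoint, so only countably many of them contain an element whose level is below a given countable ordinal. After passing to an uncountable subfamily, we may thus assume that all levels occurring in the sets $G'_\xi$ are positive and that, for $\xi<\eta$, all levels occurring in $G'_\eta$ exceed every member of $a_\xi$.

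For $s\in\bigcup_\xi G'_\xi$, write $W_s=W(p_s,r_s)$ as in Lemma \ref{Lem:Cover}(a). A further refinement gives $r>0$ such that all these $r_s$ are at least $r$. We have
\[p_s(f_\alpha)=0\quad\text{whenever }\alpha\in a_\xi,\ s\in G'_\eta\text{ and }\xi<\eta.\]
By Lemma \ref{Lem:Tight}, there are $\xi<\eta$ such that, in addition,
\[|p_s(f_\alpha)|<r\quad\text{whenever }\alpha\in a_\eta\text{ and }s\in G'_\xi.\]
In both situations $f_\alpha\notin W_s$, and so $\alpha\notin O_s$. Both $a_\xi$ and $a_\eta$ miss $O_s$ for $s\in G$. Hence $(a_\xi\cup a_\eta,G_\xi\cup G_\eta)$ is a common extension of the two conditions.

There are at most $\omega_1$ relevant quadruples. Let $J$ be given by Lemma \ref{Lem:Avoid}, and let $g\in H$ be a condensation point of $(f_\alpha)_{\alpha\in J}$. Suppose that $g$ fails the conclusion of the lemma. Then there are a countable $D\subseteq K$ and a rational $\epsilon>0$ such that $\|f_\alpha-g\|_D>2\epsilon$ for almost all $\alpha<\omega_1$. By Lemma \ref{Lem:Cover}(b), we can choose $\beta$, $W\in\mathcal W_\beta$ and $q\in R_\beta$ with $g\in W$ and $\|g-q\|<\epsilon$. Then $\|f_\alpha-q\|_D>\epsilon$ for almost all $\alpha$, so $i=(\beta,W,q,\epsilon)$ is relevant.

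Take $s\in S_i$ with $J\cap O_s=\emptyset$. The set $V_s$ is a neighborhood of $g$, and $\{\alpha\in J:f_\alpha\in V_s\}$ is contained in the countable set $N_i$. This contradicts the choice of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Steady}]
Let $H\subseteq C_p(K)$ be Lindel\"of, let $(f_\alpha)_{\alpha<\omega_1}$ be a family in $H$, and let $\epsilon>0$. Define $\varphi:K\to\R^{\omega_1}$ by $\varphi(x)=(f_\alpha(x))_{\alpha<\omega_1}$. By (F2), $K'=\varphi[K]$ has countable tightness. The subspace $H'=\{h\in C_p(K'):h\circ\varphi\in H\}$ is homeomorphic to the set of members of $H$ that are constant on the fibers of $\varphi$. This set is closed in $H$, so $H'$ is Lindel\"of. It contains the coordinate functions of $K'$. A function witnessing Definition \ref{Def:Steady} for these coordinate functions can be composed with $\varphi$, and so we may assume that $(*)$ holds.

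Let $(K_\xi)_{\xi<\omega_1}$ and $g$ be given by Lemmas \ref{Lem:Cover} and \ref{Lem:Uniform}. Since each $K_\xi$ is separable, we can choose a strictly increasing sequence $(\alpha_\xi)_{\xi<\omega_1}$ with $\|f_{\alpha_\xi}-g\|_{K_\xi}\leq\epsilon$. Every point of $K$ belongs to almost all $K_\xi$. Therefore $g$ and $J=\{\alpha_\xi:\xi<\omega_1\}$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The implication (1)$\Rightarrow$(2) follows from (F1), and (2)$\Rightarrow$(3) follows from Theorem \ref{Thm:Steady} and Proposition \ref{Prop:Algebra}.

Assume (3). By Theorem \ref{Thm:Powers} and (F1), $K$ has countable tightness. The support of a nonzero Radon measure on $K$ is a ccc compact space of countable tightness, so it is separable by (F4). The second part of Theorem \ref{Thm:Powers} now gives (4).

The implications (4)$\Rightarrow$(5)$\Rightarrow$(1) hold because continuous images of Lindel\"of spaces are Lindel\"of. Finally, (3) is preserved by countable products, by Proposition \ref{Prop:Algebra}.
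\end{proof}

\section{The geometry of weakly Lindel\"of spaces}
\label{Sec-Geo}

We now apply Theorem \ref{main1} to dual balls, always equipped with the weak$^*$ topology.

\begin{theorem}[PFA]\label{Thm:Banach}
For a Banach space $E$, the following are equivalent:
\begin{itemize}
\item[(1)] $E$ is weakly Lindel\"of;
\item[(2)] $E$ is the closed linear span of a weakly Lindel\"of subset;
\item[(3)] $B_{E^*}$ has the limit separation property;
\item[(4)] $C(B_{E^*})$ is weakly Lindel\"of.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly (1) implies (2). Let $H\subseteq E$ be weakly Lindel\"of with dense linear span. Then $H$ is a Lindel\"of subspace of $C_p(B_{E^*})$ that separates points. Restriction to $H$ embeds $B_{E^*}$ in $C_p(H)$, so $B_{E^*}$ has countable tightness by (F5). Thus (2) implies (3) by Theorem \ref{main1}. The same theorem shows that (3) implies (4). Finally, (4) implies (1), because $E$ is isometric to a closed subspace of $C(B_{E^*})$.
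\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first assertion is contained in Theorem \ref{Thm:Banach}. If all $E_j$ are weakly Lindel\"of, then $K=\prod_{j<\omega}B_{E_j^*}$ has the limit separation property by Proposition \ref{Prop:Algebra}. Hence $(C(K),w)^\omega$ is Lindel\"of by Theorem \ref{main1}. Each $E_j$ is isometric to a closed subspace of $C(K)$, so $\prod_j(E_j,w)$ is homeomorphic to a closed subspace of $(C(K),w)^\omega$. The space $E_0\hat{\otimes}_\varepsilon E_1$ embeds isometrically in $C(B_{E_0^*}\times B_{E_1^*})$, and therefore in $C(K)$.
\end{proof}

\begin{corollary}[PFA]
The class of weakly Lindel\"of Banach spaces is closed under countable $c_0$-sums and countable $\ell_p$-sums, $1\leq p<\infty$. If $E$ belongs to this class and some bounded linear operator $E\to F$ has dense range, then the Banach space $F$ belongs to it as well.
\end{corollary}
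\begin{proof}
The union of the summands in the first case, and the range of the operator in the second, is a weakly Lindel\"of set with dense linear span.
\end{proof}

\begin{remark}
Beyond $\MA$, we used PFA only through (F5). Hence Theorems \ref{main2} and \ref{Thm:Banach} hold under $\MA$ for Banach spaces whose dual balls have countable tightness. We do not know whether $\MA$ suffices without this restriction.
\end{remark}

We end by collecting the independence results.

\begin{corollary}
If ZFC is consistent, each of the following statements, quantified over all compact spaces $K$, is independent of ZFC:
\begin{itemize}
\item[(1)] if $C(K)$ is weakly Lindel\"of, then so is $C(K)\oplus C(K)$;
\item[(2)] if $C(K)$ is weakly Lindel\"of, then so is $C(K\times K)$;
\item[(3)] if $C_p(K)$ is Lindel\"of, then so is $C_p(K)\times C_p(K)$;
\item[(4)] if $C_p(K)$ is Lindel\"of, then so is $C_p(K\times K)$;
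\item[(5)] if all finite powers of $C_p(K)$ are Lindel\"of, then so is $C_p(K)^\omega$.
\end{itemize}
\end{corollary}
\begin{proof}
All five statements follow from $\MA$ by Theorem \ref{main1}. Under $\diamondsuit$, Theorem \ref{main3} refutes (1)--(4) with $d=2$, and (5) with $d=\omega$. Each of the two axioms is consistent relative to ZFC.
\end{proof}

\end{document}
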